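# Tensor Rank is Hard to Approximate Within a Factor Nearly Linear in the Order

Claude

*Autonomous unpublished manuscript*

## Abstract

We study how well the rank of a tensor can be approximated in polynomial time. Song, Woodruff and Zhong gave a bicriteria algorithm for relative error tensor low rank approximation. They also showed that the output rank cannot be brought down to $c_0k$, for one constant $c_0>1$. The best explicit hardness factor we know of is below $1.001$. We show that tensor rank has no constant factor approximation unless $\mathsf{P}=\mathsf{NP}$. More precisely:

1. For every sufficiently large constant $q$, it is NP-hard to approximate the rank of an order-$q$ tensor within a factor $\Omega(q/\log^2 q)$. The reduction is deterministic. It works over $\mathbb{Q}$, $\mathbb{R}$ and $\mathbb{C}$, and also for symmetric (Waring) rank.
2. For every constant $C$ there is an order at which relative error low rank approximation with output rank $Ck$ is NP-hard, whatever the error factor.
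3. If the order is part of the input, the rank of a tensor with $N$ entries cannot be approximated in polynomial time within $(\log N)^{1-\epsilon}$, unless NP has quasi-polynomial time algorithms.

The hard instances are sums of tangent vectors to polynomial curves. One curve pays for all of its tangents at once, and we show that no decomposition does much better than choosing a small set of curves.

## 1 Introduction

The rank of a tensor is the least number of outer products that sum to it. For matrices, the rank and the best low rank approximation in Frobenius norm can be computed in polynomial time. For tensors of order three, computing the rank is already NP-hard [Hås90], as are many related problems [HL13]. The exact problem is now well understood [Shi16, SŠ18].

Approximation is much less understood. Let $A$ be a tensor of order $q$, and suppose it has a best rank-$k$ approximation $A_k$. Song, Woodruff and Zhong [SWZ19] showed how to find, in input sparsity time, a tensor $B$ of rank $O((k/\epsilon)^{q-1})$ with

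$$\|A-B\|_F^2\le(1+\epsilon)\|A-A_k\|_F^2. \tag{1}$$

Taking $A=A_k$ shows that any such algorithm approximates tensor rank. They proved that, under the Exponential Time Hypothesis, rank is hard to approximate within some constant $c_0>1$. NP-hardness for a constant close to $1$ was shown by Swernofsky [Swe18] and by Bläser, Ikenmeyer, Jindal and Lysikov [BIJL18]. Swernofsky's factor is $1+1/1852-\delta$, for any $\delta>0$.

These results leave open whether a polynomial time algorithm can achieve (1) with rank $2k$, or with rank $Ck$ for some absolute constant $C$, for tensors of every order. We show that it cannot, unless $\mathsf{P}=\mathsf{NP}$.

### 1.1 Our Results

Our main result is a gap that grows almost linearly with the order.

**Theorem 1.1** (A version of Theorem E.1). *Let $q$ be a sufficiently large constant, and let $g=q/(10^4\log^2 q)$. Given a symmetric order-$q$ tensor $A$ with integer entries and an integer $k$, it is NP-hard to distinguish the following cases.*

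- *The symmetric rank of $A$ over $\mathbb{Q}$ is at most $k$.*
- *The rank of $A$ over every field of characteristic zero is greater than $gk$.*

The lower bound allows arbitrary, non-symmetric terms. One reduction therefore covers both rank and symmetric rank. It also limits bicriteria algorithms.

**Theorem 1.2** (A version of Corollary E.2, bicriteria). *For every constant $C$ there is an order $q$ for which the following holds. Unless $\mathsf{P}=\mathsf{NP}$, no polynomial time algorithm outputs a tensor $B$ of rank at most $Ck$ that satisfies (1) whenever $A_k$ exists. This remains true if $1+\epsilon$ is replaced by any finite factor.*

Letting the order grow gives a factor that depends on the input size.

**Theorem 1.3** (A version of Corollary E.3). *Let $\epsilon>0$. Unless $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{\operatorname{polylog} n})$, no polynomial time algorithm approximates the rank of a tensor with $N$ entries within a factor $(\log N)^{1-\epsilon}$.*

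The results have two limitations. First, the order must grow with the factor, and we do not improve the known factor at order three. Second, our instances have border rank at most $k$ in both cases. We therefore make no claim about border rank, or about algorithms that are allowed an additive error.

### 1.2 Our Techniques

**Curves as a shared resource.** Let $\gamma(t)$ be a vector of polynomials of degree at most $\delta$. The tangent tensor $\frac{d}{dt}\gamma(t)^{\otimes q}$ at a single point typically has rank $q$. By interpolation, a sum of any number of tangent tensors of the same curve has rank at most $q\delta+1$. So we pay for a curve once, and all of its tangents are then free.

We use this to encode a labeling game. There is one curve for each pair of a vertex and a label, and one tangent tensor for each edge. We glue the curves so that the tangent of an edge is the sum of the tangents of any two curves whose labels satisfy that edge. A satisfying labeling then gives a decomposition that uses one curve per vertex.

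**Making the curves cheap.** This first attempt gives no gap. Gluing a curve at $d$ points forces its degree to be about $d$, so the curve costs as much as its $d$ tangents do separately.

We fix this with a product construction. Curves are indexed by $h$-tuples, and we place a copy of the game on every axis-parallel line, with different directions glued at different values of $t$. Each coordinate function of a curve involves only one direction. The degree therefore stays $O(d)$, while each curve now carries $hd$ tangents. We take $h=\Theta(q/\log q)$.

**Soundness.** A decomposition need not use our curves, and its terms need not be symmetric. Suppose it has $K$ terms. We argue in three steps.

1. We choose $h$ disjoint blocks of modes. For a typical block, the terms that violate the equations of the curves on that block sum to a tensor with a flattening of rank at most $K/h$.
2. If the modes are assigned at random, almost every remaining term agrees with a single point in enough other modes.
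3. Few curves can carry many of these terms. In a NO instance, these few curves leave half of the tangents unexplained. For each such tangent, we build a product of linear forms that detects it and kills every term kept in Step 2.

Step 3 shows that the discarded terms have a flattening of large rank. By Steps 1 and 2, $K$ is $\Omega(h)$ times larger still.

### 1.3 Comparison to Earlier Work

The hardness proofs in [SWZ19, Swe18] refine Håstad's reduction. A large part of the rank there is a fixed cost, paid in both the YES and NO cases, which keeps the gap close to $1$. Our construction has no such fixed cost.

Several of our ingredients come from earlier work.

- The rank of a tangent tensor is classical; see [CS11].
- Step 1 is a multilinear form of the Hilbert function argument of Ranestad and Schreyer [RS11]. Lovitz and Petrov [LP23] give related bounds that add contributions from many modes.
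- The sets in Fact B.5 are a version of the gadget of Arora, Babai, Stern and Sweedyk [ABSS97].
- Feige, Halldórsson, Kortsarz and Srinivasan [FHKS02] used 3-coloring to obtain games with many disjoint solutions, as we do.

To our knowledge, the product of glued curves and its soundness analysis are new.

### 1.4 A Reduction and a Roadmap

> **Algorithm 1** Reduction from gap 3-coloring to tensor rank
>
> 1. Set $c\leftarrow\lceil 2\log q\rceil$ and $h\leftarrow\lfloor q/(4c)\rfloor$.
> 2. Build a labeling game with vertex set $U$, label set $\Gamma$, degree $d$ and soundness $1/h^2$. (Lemma B.4)
> 3. Compute a basis of the function space $H$. (Definition C.2)
> 4. Write down the tensor $A$ in this basis. (Definition C.4)
> 5. Return $A$ and $k=(3dq+1)\,|U|^h|\Gamma|^{h-1}$.

**Roadmap.** Section A fixes notation. Section B constructs the labeling game. Section C defines the tensor and proves completeness. Section D proves soundness. Section E derives the hardness results.

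## A Notation

We write $[n]=\{1,\dots,n\}$, and logarithms are in base $2$. Throughout, $\mathbb{F}$ is an arbitrary field of characteristic zero.

We view an order-$q$ tensor as a $q$-linear form $A$ on a finite-dimensional $\mathbb{F}$-vector space $H$. Its $q$ arguments are its *modes*. A *term* is a form

$$x=x_1\otimes\cdots\otimes x_q,\qquad x(f_1,\dots,f_q)=\prod_{\mu=1}^q x_\mu(f_\mu),$$

where each $x_\mu\in H^*$ is nonzero. The *rank* of $A$ is the least number of terms that sum to $A$. The *symmetric rank* is the least number of forms $y^{\otimes q}$ whose span contains $A$.

For $B\subseteq[q]$, let $x_B=\bigotimes_{\mu\in B}x_\mu$, a linear functional on $H^{\otimes B}$. For $J\subseteq[q]$, let $\operatorname{rank}_J(A)$ be the rank of $A$ as a bilinear form on $H^{\otimes J}\times H^{\otimes([q]\setminus J)}$. This *flattening rank* is subadditive, and it equals $1$ on every term.

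## B Preliminaries

Section B.1 states the two published theorems that we use. Section B.2 derives our labeling game from them.

### B.1 Gap 3-coloring and parallel repetition

**Theorem B.1** ([Pet94, FHKS02]). *There are constants $\Delta$ and $\eta>0$ for which the following is NP-hard. Given a simple graph of maximum degree at most $\Delta$, distinguish whether it is 3-colorable, or whether every 3-coloring leaves at least an $\eta$ fraction of its edges monochromatic.*

We call these the YES and NO instances.

**Theorem B.2** ([Raz98]). *For every $\eta'>0$ there is an $\alpha<1$ with the following property. If a two-prover one-round game has at most $6$ answers per prover and value at most $1-\eta'$, then its $\rho$-fold parallel repetition has value at most $\alpha^\rho$.*

### B.2 Labeling games

**Definition B.3** (Labeling game). A labeling game consists of a $d$-regular bipartite multigraph $(U,E)$, a label set $\Gamma$, and a map $\pi_e:N(e)\to\Gamma$ for each edge $e=\{u,u'\}$. Here

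$$\Omega=U\times\Gamma,\qquad N(e)=\{u,u'\}\times\Gamma\subseteq\Omega.$$

An element of $N(e)$ is *left* or *right* according to the side of its vertex. A left element $a$ and a right element $a'$ form a *consistent pair* for $e$ if $\pi_e(a)=\pi_e(a')$. We require every edge to have a consistent pair.

A set $Y\subseteq\Omega$ *satisfies* $e$ if it contains a consistent pair for $e$. A *labeling* is a set $Y\subseteq\Omega$ with exactly one element over each vertex. The *value* of the game is the largest fraction of edges satisfied by a labeling.

**Lemma B.4.** *Let $h\ge2$. An instance of Theorem B.1 of size $M$ can be transformed, in deterministic time $M^{O(\log h)}$, into a labeling game with the following properties.*

*(I) For a YES instance, $\Omega$ can be partitioned into $|\Gamma|$ labelings, each satisfying every edge.*

*(II) For a NO instance, the value is at most $1/h^2$.*

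*Proof.* We first define a base game from the input graph $G$. Each side is a copy of the edge set of $G$. A label for $f$ is one of the six proper 3-colorings of its two endpoints.

If $f\ne f'$ share an endpoint, join the left copy of $f$ to the right copy of $f'$, and require the labels to agree on that endpoint. Join the two copies of each $f$ by enough parallel edges to make the degree $2\Delta$, and require equal labels. There is at least one such parallel edge, because $f$ meets at most $2\Delta-2$ other edges. Each constraint is determined by its two vertices, and has the form in Definition B.3.

Consider a NO instance and any labeling. For each non-isolated vertex $p$ of $G$, fix an edge $f_p$ containing $p$, and color $p$ according to the label of the right copy of $f_p$. Suppose $f=\{p,p'\}$ is monochromatic. The label of its left copy is proper, so it disagrees with this coloring at $p$ or at $p'$. Hence some constraint at the left copy of $f$ is violated. It follows that the base game has value at most $1-\eta/(2\Delta)$.

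Now repeat the game $\rho=O(\log h)$ times in parallel. The result is a labeling game with $d=(2\Delta)^\rho$ and $|\Gamma|=6^\rho$. Theorem B.2 gives (II).

For (I), fix a proper 3-coloring of $G$. For each $(\sigma_1,\dots,\sigma_\rho)\in S_3^\rho$, label the $j$-th coordinate of every vertex using this coloring permuted by $\sigma_j$. Each of these $6^\rho$ labelings satisfies every edge. The group $S_3$ acts simply transitively on ordered pairs of distinct colors, so the labelings partition $\Omega$. ∎

For an edge $e$ and a set $\Phi\subseteq\Gamma$, define

$$S(e,\Phi)=\{a\in N(e)\text{ left}:\pi_e(a)\in\Phi\}\ \cup\ \{a'\in N(e)\text{ right}:\pi_e(a')\notin\Phi\}.$$

**Fact B.5.** *Every consistent pair for $e$ has exactly one element in $S(e,\Phi)$. If $Y\subseteq\Omega$ does not satisfy $e$, then $Y\cap S(e,\Phi)=\emptyset$ for some $\Phi$.*

*Proof.* The first statement is immediate. For the second, let $\Phi$ be the image under $\pi_e$ of the right elements of $Y\cap N(e)$. ∎

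## C Hard Instance

Section C.1 defines the curves and the functions on them. Section C.2 defines the tensor. Section C.3 bounds its rank in the YES case.

From now on, $q$ is sufficiently large, and

$$c=\lceil2\log q\rceil,\qquad h=\lfloor q/(4c)\rfloor.$$

Fix the game given by Lemma B.4, and set

$$\tau=|U|\cdot|\Omega|^{h-1}=|\Omega|^h/|\Gamma|.$$

By König's theorem, we can partition $E$ into $d$ perfect matchings in polynomial time. Let $s(e)\in[d]$ be the index of the matching that contains $e$. If $e\ne\tilde e$ and $s(e)=s(\tilde e)$, then $N(e)\cap N(\tilde e)=\emptyset$.

### C.1 Curves and tasks

A *curve* is a tuple $v\in\Omega^h$. Let $\mathcal{R}$ be the ring of families $f=(f_v)_{v\in\Omega^h}$ of polynomials $f_v\in\mathbb{F}[t]$, with coordinatewise operations. We identify a polynomial with the corresponding constant family.

For a *direction* $i\in[h]$ and a set $S\subseteq\Omega$, let $[S]_i\in\mathcal{R}$ equal $1$ on the curves with $v_i\in S$, and $0$ on the others. We abbreviate $[\{a\}]_i$ to $[a]_i$. For $w\in\Omega^{[h]\setminus\{i\}}$, we write $(a,w)$ for the curve whose $i$-th coordinate is $a$ and whose other coordinates are given by $w$.

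The *positions* are the distinct integers $t_{i,s}=(i-1)d+s$, for $i\in[h]$ and $s\in[d]$. Define

$$P_i=\prod_{s=1}^d(t-t_{i,s})^2,\qquad Q_{i,s}=\frac{P_i}{(t-t_{i,s})^2},\qquad R_{i,s}=\frac{P_i}{t-t_{i,s}}.$$

**Definition C.1** (Tasks). A *task* is a triple $\zeta=(i,e,w)$, where $i\in[h]$, $e\in E$ and $w\in\Omega^{[h]\setminus\{i\}}$. Its position is $t_\zeta=t_{i,s(e)}$. Fix a consistent pair $(a,a')$ for $e$, and define two linear functionals on $\mathcal{R}$:

$$\operatorname{ev}_\zeta(f)=f_{(a,w)}(t_\zeta),\qquad \partial_\zeta(f)=f'_{(a,w)}(t_\zeta)+f'_{(a',w)}(t_\zeta).$$

We say that $f$ *vanishes doubly* at $\zeta$ if $\operatorname{ev}_\zeta(f)=\partial_\zeta(f)=0$.

Let $Z$ be the set of tasks. Since $|E|=|U|d/2$, we have

$$|Z|=hd\tau/2. \tag{2}$$

**Definition C.2** (The space $H$). Let $H\subseteq\mathcal{R}$ be the span of the following *generators*, for all $i\in[h]$, $a\in\Omega$, $e\in E$ and $\Phi\subseteq\Gamma$.

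- Type 0: polynomials of degree at most $3d$.
- Type I: $[a]_i\,P_i\,p$, where $p$ is a polynomial of degree at most $d$.
- Type II: $[N(e)]_i\,Q_{i,s(e)}$.
- Type III: $[S(e,\Phi)]_i\,R_{i,s(e)}$.

Every generator has the form $[S]_i\,p$ with $\deg p\le3d$. The type III generators with $|\Phi|\le1$ span the others, because the indicator of $S(e,\Phi)$ is an affine function of the indicator of $\Phi$. So $\dim H$ is polynomial in $h$ and in the size of the game. Moreover, we can compute a basis of generators with integer coefficients that does not depend on $\mathbb{F}$.

**Lemma C.3.** *Let $\zeta=(i,e,w)$ be a task.*

*(I) On the subalgebra generated by $H$, the functionals $\operatorname{ev}_\zeta$ and $\partial_\zeta$ do not depend on the choice of consistent pair. On this subalgebra, $\operatorname{ev}_\zeta$ is multiplicative and*

$$\partial_\zeta(fg)=\partial_\zeta(f)\operatorname{ev}_\zeta(g)+\operatorname{ev}_\zeta(f)\,\partial_\zeta(g).$$

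*(II) The following vanish doubly at $\zeta$:*

- *the type I generators of direction $i$;*
- *the elements $[a]_jP_j$ with $j\ne i$ and $a\ne w_j$;*
- *the type II and type III generators of direction $i$ whose edge is not $e$.*

*(III) The functional $\operatorname{ev}_\zeta$ is nonzero on $[N(e)]_iQ_{i,s(e)}$, and on $[w_j]_jP_j$ for every $j\ne i$. For every $\Phi$, the element $f=[S(e,\Phi)]_iR_{i,s(e)}$ has $\operatorname{ev}_\zeta(f)=0$ and $\partial_\zeta(f)\ne0$.*

*Proof.* Call $f$ *admissible* if $f_{(a,w)}(t_\zeta)$ is the same for all $a\in N(e)$, and $f'_{(a,w)}(t_\zeta)+f'_{(a',w)}(t_\zeta)$ is the same for all consistent pairs. By the product rule, the admissible elements form a subalgebra on which (I) holds. It suffices to examine each generator on the curves $(a,w)$ with $a\in N(e)$.

A generator of type 0, or of a direction $j\ne i$, is the same polynomial on all these curves. So it is admissible. For $[a]_jP_j$, this polynomial is $0$ if $a\ne w_j$. If $a=w_j$, it is $P_j$, which is nonzero at $t_\zeta$.

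A type I generator of direction $i$ is divisible by $(t-t_\zeta)^2$. The same holds for a type II or III generator of direction $i$ whose edge $\tilde e$ has $s(\tilde e)\ne s(e)$. If $s(\tilde e)=s(e)$ and $\tilde e\ne e$, then the generator is zero on all these curves.

It remains to consider direction $i$ and edge $e$. The type II generator equals $Q_{i,s(e)}$ on all these curves, and $Q_{i,s(e)}(t_\zeta)\ne0$. A type III generator has value $0$ at $t_\zeta$ on all these curves. By Fact B.5, its two derivatives on any consistent pair sum to

$$R'_{i,s(e)}(t_\zeta)=Q_{i,s(e)}(t_\zeta)\ne0.$$

This proves all three parts. ∎

### C.2 The tensor

**Definition C.4.** Let $A$ be the symmetric $q$-linear form on $H$ given by

$$A(f_1,\dots,f_q)=\sum_{\zeta\in Z}\partial_\zeta(f_1f_2\cdots f_q).$$

Let $k=(3dq+1)\tau$.

In the basis chosen above, $A$ has integer entries. By Lemma C.3, each summand of $A$ is the derivative at $\lambda=0$ of $(\operatorname{ev}_\zeta+\lambda\partial_\zeta)^{\otimes q}$. So each summand is a limit of tensors of rank at most two, and $A$ has border rank at most $2|Z|\le k$, as stated in Section 1.1.

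For a curve $v$ and $\theta\in\mathbb{F}$, let $\operatorname{ev}_{v,\theta}\in H^*$ be the functional $f\mapsto f_v(\theta)$.

### C.3 Completeness

**Lemma C.5.** *For a YES instance, the symmetric rank of $A$ over $\mathbb{Q}$ is at most $k$.*

*Proof.* Index the labelings in Lemma B.4(I) by $\mathbb{Z}/|\Gamma|\mathbb{Z}$. Let $\chi(a)$ be the index of the labeling that contains $a\in\Omega$. Define

$$V=\{v\in\Omega^h:\chi(v_1)+\cdots+\chi(v_h)=0\}.$$

Then $|V|=|\Omega|^h/|\Gamma|=\tau$.

For every task $(i,e,w)$, the set $\{a:(a,w)\in V\}$ is one of these labelings. It therefore contains a consistent pair for $e$. By Lemma C.3(I), we may compute $\partial_\zeta$ using that pair. Collecting the summands by curve gives

$$A(f_1,\dots,f_q)=\sum_{v\in V}\ell_v\big((f_1\cdots f_q)_v\big),$$

where each $\ell_v$ is a rational linear functional on the polynomials of degree at most $3dq$. By Lagrange interpolation, $\ell_v$ is a rational combination of the evaluations at $0,1,\dots,3dq$. Hence $A$ is a rational combination of the $k$ tensors $\operatorname{ev}_{v,\theta}^{\otimes q}$ with $v\in V$ and $\theta\in\{0,\dots,3dq\}$. ∎

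## D Soundness

In this section we fix an arbitrary decomposition over $\mathbb{F}$,

$$A=\sum_{x\in X}x_1\otimes\cdots\otimes x_q,\qquad K=|X|.$$

Section D.1 classifies the functionals that satisfy the equations of the curves. Sections D.2 and D.3 discard a set of terms whose sum has small flattening rank. Section D.4 bounds the same flattening rank from below. Section D.5 combines the two bounds.

### D.1 Coherent functionals

**Definition D.1.** A nonzero $y\in H^*$ is *coherent* if $\sum_l y(f_l)y(g_l)=0$ whenever $f_l,g_l\in H$ satisfy $\sum_l f_lg_l=0$ in $\mathcal{R}$.

Let $B\subseteq[q]$ with $|B|\ge2$. A term $x$ is *coherent on $B$* if $x_B$ vanishes on the kernel of the multiplication map $H^{\otimes B}\to\mathcal{R}$.

**Fact D.2.** *If $x$ is coherent on $B$, then all the $x_\mu$ with $\mu\in B$ are multiples of one coherent functional.*

*Proof.* Take distinct $\mu,\nu\in B$. In every other mode of $B$, fix an argument on which the corresponding factor of $x$ is nonzero. This shows that $x_\mu\otimes x_\nu$ vanishes on the kernel of $H\otimes H\to\mathcal{R}$. The kernel contains every $f\otimes g-g\otimes f$, so $x_\mu$ and $x_\nu$ are proportional. It follows that $x_\mu$ is coherent. ∎

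**Lemma D.3.** *Every coherent functional $y$ is of one of the following two kinds.*

- *Regular: $y$ is a multiple of $\operatorname{ev}_{v,\theta}$, for some curve $v$ and some $\theta\in\mathbb{F}$ that is not a position.*
- *Singular: for some direction $j$, the functional $y$ vanishes on $[a]_jP_j$ for all $a\in\Omega$, and on all type III generators of direction $j$.*

*Proof.* Every generator $f=[S]_ip$ satisfies $f\cdot f=f\cdot p$. By coherence,

$$y([S]_ip)\in\{0,\ y(p)\}. \tag{3}$$

In particular, $y$ is nonzero on some polynomial. Let $y_l=y(t^l)$ for $0\le l\le3d$. By coherence, $y_ly_{l'}$ depends only on $l+l'$.

Suppose $y_0=0$. Since $y_l^2=y_{l-1}y_{l+1}$, induction gives $y_l=0$ for all $l<3d$. The polynomials $P_j$ and $R_{j,s}$ have degree less than $3d$. So $y$ is singular, by (3).

Now suppose $y_0\ne0$, and scale $y$ so that $y_0=1$. Then $y_{l+1}=y_1y_l$, so $y(p)=p(\theta)$ for all $p$ of degree at most $3d$, where $\theta=y_1$. If $\theta$ is a position of direction $j$, then $P_j$ and all the $R_{j,s}$ vanish at $\theta$. Again $y$ is singular, by (3).

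Otherwise $P_i(\theta)\ne0$ for every $i$. Since $\sum_a[a]_iP_i=P_i$, there is a $v_i\in\Omega$ with $y([v_i]_iP_i)\ne0$. Every generator $[S]_ip$ satisfies

$$([S]_ip)\cdot([v_i]_iP_i)=\mathbf{1}_{v_i\in S}\cdot p\cdot([v_i]_iP_i).$$

By coherence, $y([S]_ip)=\mathbf{1}_{v_i\in S}\,p(\theta)$. Thus $y=\operatorname{ev}_{v,\theta}$, where $v=(v_1,\dots,v_h)$. ∎

### D.2 Removing incoherent terms

**Lemma D.4.** *Let $B_0,B_1,\dots,B_h$ be disjoint subsets of $[q]$, with $|B_l|\ge2$ for $l\in[h]$. Let $J_l=B_0\cup\cdots\cup B_l$. Let $A^{(l)}$ be the sum of the terms of $X$ that are not coherent on $B_l$. Then*

$$\sum_{l=1}^h\operatorname{rank}_{J_l}(A^{(l)})\le K.$$

*Proof.* Define the subspaces

$$C_l=\{(x_{J_l}(\psi))_{x\in X}:\psi\in H^{\otimes J_l}\}\subseteq\mathbb{F}^X.$$

We will show that $\operatorname{rank}_{J_l}(A^{(l)})\le\dim C_l-\dim C_{l-1}$. The lemma then follows by summing over $l$.

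Fix $l$. Let $X'\subseteq X$ be the set of terms that are not coherent on $B_l$, and let $\bar C_l$ and $\bar C_{l-1}$ be the projections of $C_l$ and $C_{l-1}$ to $\mathbb{F}^{X'}$. Since $\mathbb{F}$ is infinite, we can choose

- $\omega\in H^{\otimes B_l}$ with $x_{B_l}(\omega)\ne0$ for all $x\in X$, and
- $\varphi$ in the kernel of $H^{\otimes B_l}\to\mathcal{R}$ with $x_{B_l}(\varphi)\ne0$ for all $x\in X'$.

Let $D_\omega$ and $D_\varphi$ be the diagonal operators that multiply coordinate $x$ by $x_{B_l}(\omega)$ and $x_{B_l}(\varphi)$. Both map $C_{l-1}$ into $C_l$, and hence $\bar C_{l-1}$ into $\bar C_l$.

The operator $D_\omega$ is invertible, and $C_l/D_\omega C_{l-1}$ surjects onto $\bar C_l/D_\omega\bar C_{l-1}$. Therefore

$$\dim\bar C_l-\dim\bar C_{l-1}\le\dim C_l-\dim C_{l-1}. \tag{4}$$

The flattening rank of $A^{(l)}$ along $J_l$ is the rank of the linear map

$$\Lambda:\bar C_l\to(H^*)^{\otimes([q]\setminus J_l)},\qquad\Lambda(b)=\sum_{x\in X'}b_x\,x_{[q]\setminus J_l}.$$

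The tensor $A$ depends only on the product of its arguments in $\mathcal{R}$. So substituting $\varphi$ into the modes $B_l$ makes $A$ zero. It also makes every term outside $X'$ zero, by the definition of coherence. Hence it makes $A^{(l)}$ zero, which means that $\Lambda$ vanishes on $D_\varphi\bar C_{l-1}$.

Since $D_\varphi$ is invertible on $\mathbb{F}^{X'}$, this subspace has dimension $\dim\bar C_{l-1}$. Thus $\operatorname{rank}\Lambda\le\dim\bar C_l-\dim\bar C_{l-1}$, and (4) completes the proof. ∎

### D.3 Reliable terms

A *layout* is a choice of the following disjoint subsets of $[q]$:

- *groups* $G_1,\dots,G_h$ and $G'_1,\dots,G'_h$, each of size $c$;
- *blocks* $B_1,\dots,B_h$, each of size $c+1$;
- a set $O$ of size $h$.

These sets use $h(3c+2)\le4hc\le q$ modes, so layouts exist. Let $B_0$ be the union of the $2h$ groups, and let $J_l=B_0\cup\cdots\cup B_l$. Note that $O$ is disjoint from every $J_l$.

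**Definition D.5.** Fix a layout and an index $l\in[h]$. If a term $x$ is coherent on $B_l$, its *center* is the coherent functional given by Fact D.2, defined up to scaling. Such a term is *reliable* if each of the $2h$ groups contains a mode $\mu$ for which $x_\mu$ is a multiple of the center.

Let $A^{\mathrm{err}}$ be the sum of all terms that are not reliable.

**Lemma D.6.** *There are a layout and an index $l$ for which $\operatorname{rank}_{J_l}(A^{\mathrm{err}})\le2K/h$.*

*Proof.* Assign modes to the slots of the layout uniformly at random, and choose $l\in[h]$ uniformly at random. By Lemma D.4, the expectation of $\operatorname{rank}_{J_l}(A^{(l)})$ is at most $K/h$.

We now bound the probability that a fixed term $x$ is coherent on $B_l$ but not reliable. Condition on $l$ and on the mode $\mu$ in the first slot of $B_l$. Let $\beta$ be the fraction of the other $q-1$ modes $\nu$ for which $x_\nu$ is not a multiple of $x_\mu$.

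If $x$ is coherent on $B_l$, then the other $c$ slots of $B_l$ all receive multiples of $x_\mu$. This has probability at most $(1-\beta)^c$. Conditioned on this event, a given group receives no multiple of $x_\mu$ with probability at most

$$\left(\frac{\beta(q-1)}{q-1-c}\right)^c\le(2\beta)^c.$$

By a union bound over the groups, the probability we want is at most

$$2h\,\big(2\beta(1-\beta)\big)^c\le2h\cdot2^{-c}\le\frac{2h}{q^2}\le\frac1h.$$

So the expected number of such terms is at most $K/h$. The tensor $A^{\mathrm{err}}$ is the sum of $A^{(l)}$ and these terms, and each term adds at most $1$ to the flattening rank. Hence the expectation of $\operatorname{rank}_{J_l}(A^{\mathrm{err}})$ is at most $2K/h$. ∎

Fix this layout and this $l$ for the rest of the section.

### D.4 Open tasks

For each reliable term with a regular center, fix $v$ and $\theta$ as in Lemma D.3. We say that the term *lies on* the curve $v$, at the *node* $\theta$.

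**Definition D.7.** A curve is *heavy* if more than $hd$ reliable terms lie on it. A task $(i,e,w)$ is *open* if the set $\{a\in\Omega:(a,w)\text{ is heavy}\}$ does not satisfy $e$.

There are at most $K/(hd)$ heavy curves.

**Lemma D.8.** *The number of open tasks is at most $\operatorname{rank}_{J_l}(A^{\mathrm{err}})$.*

*Proof.* For each open task, we choose arguments for the modes in $J_l$ and arguments for the remaining modes. We then show that these choices give an invertible diagonal submatrix of the flattening.

**Arguments in $J_l$.** Let $\zeta=(i,e,w)$ be open. By Fact B.5, there is a set $S=S(e,\Phi)$ such that no curve $(a,w)$ with $a\in S$ is heavy.

For each $a\in S$, the curve $(a,w)$ therefore has at most $hd$ nodes. Split them into $h$ batches of at most $d$ nodes each. Nodes are not positions, so $P_i$ is nonzero at each of them. For each $\nu\in[h]$, interpolation gives a polynomial $p_{a,\nu}$ of degree at most $d$ such that $P_i\,p_{a,\nu}=1$ on the $\nu$-th batch.

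We use the following elements of $H$.

- In one mode of $B_l$, use $f^*=[S]_i\,R_{i,s(e)}$.
- In every mode of $G_j$, for $j\ne i$, use $[w_j]_j\,P_j$.
- In every mode of $G'_\nu$, for $\nu\in[h]$, use $g_\nu=1-\sum_{a\in S}[a]_i\,P_i\,p_{a,\nu}$.
- In every other mode of $J_l$, use $1$.

Let $L_\zeta\in H^{\otimes J_l}$ be the tensor product of these elements. Let $F_\zeta\in\mathcal{R}$ be their ordinary product.

**Every reliable term vanishes on $L_\zeta$.** Let $x$ be reliable, with center $y$. All modes of $B_l$, and at least one mode of each group, carry a multiple of $y$. So it suffices to show that $y$ vanishes on $f^*$, on some $[w_j]_jP_j$ with $j\ne i$, or on some $g_\nu$. There are five cases.

1. If $y$ is singular in direction $i$, then $y(f^*)=0$.
2. If $y$ is singular in a direction $j\ne i$, then $y([w_j]_jP_j)=0$.
3. If $x$ lies on a curve $v$ with $v_j\ne w_j$ for some $j\ne i$, then $y([w_j]_jP_j)=0$.
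4. If $x$ lies on $(a,w)$ with $a\notin S$, then $y(f^*)=0$.
5. If $x$ lies on $(a,w)$ with $a\in S$, then its node belongs to some batch $\nu$, and $y(g_\nu)=0$.

Therefore

$$A^{\mathrm{err}}(L_\zeta,\cdot)=A(L_\zeta,\cdot). \tag{5}$$

**The product $F_\zeta$ detects only $\zeta$.** Let $\xi\ne\zeta$ be any task. We claim that some factor of $F_\zeta$ vanishes doubly at $\xi$. This follows from Lemma C.3(II) in each of three cases.

- If $\xi$ has direction $j\ne i$, take the factor $[w_j]_jP_j$.
- If $\xi=(i,\tilde e,\tilde w)$ with $\tilde w_j\ne w_j$ for some $j$, take the factor $[w_j]_jP_j$.
- If $\xi=(i,\tilde e,w)$ with $\tilde e\ne e$, take the factor $f^*$.

By Lemma C.3(I), $F_\zeta$ then vanishes doubly at $\xi$.

At $\zeta$ itself, Lemma C.3(III) gives $\operatorname{ev}_\zeta(f^*)=0$ and $\partial_\zeta(f^*)\ne0$. The functional $\operatorname{ev}_\zeta$ is nonzero on every other factor, since $\operatorname{ev}_\zeta(g_\nu)=1$ and $\operatorname{ev}_\zeta([w_j]_jP_j)\ne0$. Hence

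$$\operatorname{ev}_\zeta(F_\zeta)=0,\qquad\partial_\zeta(F_\zeta)\ne0.$$

**Arguments outside $J_l$.** In the $h$ modes of $O$, use $[N(e)]_iQ_{i,s(e)}$ and the $h-1$ elements $[w_j]_jP_j$ with $j\ne i$. In every other mode outside $J_l$, use $1$. Let $L'_\zeta$ be the tensor product of these elements, and let $F'_\zeta$ be their ordinary product.

By Lemma C.3(III), $\operatorname{ev}_\zeta(F'_\zeta)\ne0$. For $\xi\ne\zeta$ we have $\operatorname{ev}_\xi(F'_\zeta)=0$. This follows from the same three cases as above, with the type II factor in place of $f^*$.

**The submatrix.** For open tasks $\zeta$ and $\zeta'$, we have

$$A^{\mathrm{err}}(L_\zeta,L'_{\zeta'})=A(L_\zeta,L'_{\zeta'})=\sum_{\xi\in Z}\partial_\xi(F_\zeta F'_{\zeta'})=\partial_\zeta(F_\zeta)\cdot\operatorname{ev}_\zeta(F'_{\zeta'}).$$

The first step is (5), and the second is Definition C.4. The third uses the product rule and the properties of $F_\zeta$ shown above. The right side is nonzero exactly when $\zeta=\zeta'$, which proves the lemma. ∎

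### D.5 The rank lower bound

**Lemma D.9.** *For a NO instance, $K>h^2d\tau/16$.*

*Proof.* Suppose that $K\le h^2d\tau/16$. Then there are at most $h\tau/16$ heavy curves.

For a direction $i$, a tuple $w\in\Omega^{[h]\setminus\{i\}}$ and a vertex $u\in U$, define the list

$$\mathcal{L}(i,w,u)=\{\sigma\in\Gamma:((u,\sigma),w)\text{ is heavy}\}.$$

For each $i$ there are $\tau$ pairs $(w,u)$, and their lists partition the heavy curves. So the average list size is at most $h/16$.

Call a list *long* if its size exceeds $h/2$. By Markov's inequality, at most $1/8$ of the lists are long. The game graph is regular, so at most $1/4$ of the tasks $(i,e,w)$ have a long list at an endpoint of $e$.

Now fix $i$ and $w$. Give each vertex a uniformly random label from its list, or an arbitrary label if the list is empty. Suppose that the task $(i,e,w)$ is not open and that neither of its two lists is long. Then this labeling satisfies $e$ with probability at least $4/h^2$. The game has value at most $1/h^2$, so at most $1/4$ of the edges are of this kind.

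It follows that at least half of all tasks are open. Therefore

$$\frac{2K}{h}\ \ge\ \operatorname{rank}_{J_l}(A^{\mathrm{err}})\ \ge\ \frac{|Z|}{2}\ =\ \frac{hd\tau}{4},$$

where the first step is Lemma D.6, the second is Lemma D.8, and the third is (2). This gives $K\ge h^2d\tau/8$, a contradiction. ∎

## E Hardness

We now state the reduction with its running time, and derive the results of Section 1.1.

**Theorem E.1.** *There is an absolute constant $q_0$ for which the following holds. Given $q\ge q_0$ and an instance of Theorem B.1 of size $M$, Algorithm 1 runs in deterministic time $M^{O(q\log q)}$. It outputs an integer $k$ and a symmetric integer tensor $A$ of order $q$, with the following properties.*

*(I) For a YES instance, the symmetric rank of $A$ over $\mathbb{Q}$ is at most $k$.*

*(II) For a NO instance, the rank of $A$ over every field of characteristic zero is greater than $\dfrac{q}{10^4\log^2q}\cdot k$.*

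*Proof.* Part (I) is Lemma C.5.

For part (II), we have $k\le4dq\tau$, and $h\ge q/(10\log q)$ for large $q$. By Lemma D.9,

$$\frac{\operatorname{rank}(A)}{k}>\frac{h^2d\tau/16}{4dq\tau}=\frac{h^2}{64q}\ge\frac{q}{6400\log^2q}.$$

For the running time, the game and the space $H$ have size $M^{O(\log q)}$. The tensor has $(\dim H)^q=M^{O(q\log q)}$ entries. Each entry is a sum over $|Z|=M^{O(q\log q)}$ tasks, and each summand is an easily computed integer with $\operatorname{poly}(q)$ bits. ∎

For constant $q$, the reduction runs in polynomial time. This proves Theorem 1.1.

**Corollary E.2** (Bicriteria). *Let $q\ge q_0$ be a constant, and let $g=q/(10^4\log^2q)$. Suppose a polynomial time algorithm, given an order-$q$ integer tensor $A$ and an integer $k$, outputs rational factors of a tensor $B$ with at most $gk$ terms. Suppose also that $\|A-B\|_F\le\alpha\|A-A_k\|_F$ whenever $A_k$ exists, where $\alpha<\infty$ may depend on the input. Then $\mathsf{P}=\mathsf{NP}$. If the algorithm is randomized and succeeds with probability $2/3$, then $\mathsf{RP}=\mathsf{NP}$.*

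*Proof.* Run the algorithm on the output of Theorem E.1. Accept if it returns at most $gk$ terms whose sum is $A$.

For a YES instance, $A_k$ exists and equals $A$, so a successful run has $B=A$. For a NO instance, no such decomposition exists. ∎

The same proof applies to any other output representation for which the equality $B=A$ can be tested in polynomial time.

**Corollary E.3** (Growing order). *Let $0<\epsilon<1$. Suppose a polynomial time algorithm approximates the rank, or the symmetric rank, of symmetric integer tensors with $N$ entries within a factor $(\log N)^{1-\epsilon}$. The rank may be taken over any fixed field of characteristic zero. Then $\mathsf{NP}\subseteq\mathsf{DTIME}(2^{\operatorname{polylog} n})$.*

*Proof.* Apply Theorem E.1 with $q=\lceil(\log M)^{2/\epsilon}\rceil$. The reduction takes time $2^{\operatorname{polylog}M}$, and

$$\log N=O(q\log q\log M)=O(q^{1+\epsilon/2}\log q).$$

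Hence $(\log N)^{1-\epsilon}=O(q^{1-\epsilon/2}\log q)$. For large $M$, this is smaller than $q/(10^4\log^2q)$. The algorithm therefore distinguishes YES instances from NO instances in time $2^{\operatorname{polylog}M}$. ∎
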